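\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\F{{\mathcal F}}
\def\I{{\mathbf 1}}
\def\eps{\varepsilon}
\def\g{\gamma}

\begin{document}

\title{Favourite Points of Fractional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=\{X(t),\,t\in\R_+\}$ be a real-valued fractional Brownian motion of index $H$, and let $v(t)$ be a point where its local time at time $t$ is largest. We prove that $|v(t)|\to\infty$ almost surely if and only if $H>1/5$. For $H<1/5$ the origin is the unique favourite point at arbitrarily large times.

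We also find the rate of escape. The closest returns of $v(t)$ are of size $t^H(\log t)^{-1/\kappa+o(1)}$, where $\kappa=1$ for $H\ge1/3$ and $\kappa=(5H-1)/(2H)$ for $1/5<H<1/3$. For $H=1/5$ they are of size $\exp(-(\log t)^{2+o(1)})$.
\end{abstract}

{\sc Running head:} Favourite Points of Fractional Brownian Motion

{\sc 2020 AMS Classification Numbers:} Primary 60G22, 60G17, 60J55.

\section{Introduction}

The most visited points of a recurrent process have been studied since the work of Erd\H os and R\'ev\'esz (1984). One might expect the starting point to be the favourite infinitely often. Bass and Griffin (1985) proved that, on the contrary, the favourite points of Brownian motion and of simple random walk tend to infinity. Their theorem was extended to symmetric stable processes by Bass et al. (2000), and to other symmetric L\'evy and Markov processes by Marcus (2001) and Eisenbaum and Khoshnevisan (2002). In the Brownian case the rate of escape is $t^{1/2}(\log t)^{-1+o(1)}$ [see Lifshits and Shi (2004) and Bass (2023)]. All these results rest on Ray--Knight or isomorphism theorems, and hence on the Markov property. As far as we know, it has not been decided for any $H\neq1/2$ whether the favourite points of fractional Brownian motion are transient.

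Our aim is to answer this question for every $H$. We start from the method by which Tudor and Xiao (2007) proved Chung's law for bifractional Brownian motion, and which goes back in part to Monrad and Rootz\'en (1995) and Talagrand (1995). One splits a stochastic integral representation into frequency bands to gain independence, uses local nondeterminism for the estimates, and gets a zero-one law from the Lamperti transformation. We apply the splitting to the local time itself. When the bands are revealed one after another, the conditional expectation of the local time is a martingale with almost Gaussian increments. This takes the place of the Ray--Knight theorem.

Recall that fractional Brownian motion (fBm) of index $H\in(0,1)$ is the continuous centered Gaussian process with $X(0)=0$ and
\[
\E\big(X(t)-X(s)\big)^2=c_{_{1,1}}|t-s|^{2H}.
\]
The value of $c_{_{1,1}}>0$ plays no role. Let $L(x,I)$ be the jointly continuous local time of $X$ on the interval $I$, and put $L^*(I)=\max_xL(x,I)$. Here and below we write $t$ in place of $I$ when $I=[0,t]$. The set of \emph{favourite points} at time $t>0$ is
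\[
V(t)=\big\{x\in\R:\ L(x,t)=L^*(t)\big\}.
\]

We show in Theorem \ref{Th:main} that the Bass--Griffin theorem holds for $H>1/5$ and fails for $H\le1/5$. In the transient case the rate of escape is $t^H(\log t)^{-1/\kappa+o(1)}$, where
\begin{equation}\label{Eq:kappa}
\kappa=\min\{1,\,2-\g\},\qquad \g=\frac{1-H}{2H}.
\end{equation}
The number $\g$ is the order of smoothness of $x\mapsto L(x,t)$ [cf. Geman and Horowitz (1980)], and $H=1/3,\,1/5$ correspond to $\g=1,\,2$. This explains the two transitions. When $\g>1$ the local time has a slope at the origin, and there are times at which the slope vanishes. At such a time the origin is a favourite if the local time lies below its tangent. That is a constraint on every small scale when $\g\le2$, but on finitely many scales only when $\g>2$.

Two earlier lines of work are close to ours. Mixed Gaussian limits in law for additive functionals of fBm were obtained by Hu et al. (2014) and, with a martingale in the time variable, by Jaramillo et al. (2023). We need a coupling on many scales at once, which limits in law do not provide. The exponents $1$ and $2-\g$ in (\ref{Eq:kappa}) are those of the two-sided persistence problems for fBm and integrated fBm [see Molchan (1999, 2017) and Sinai (1992)]. We prove the versions that we use.

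Section 2 expands the local time over frequency bands. Section 3 couples the terms of this expansion with independent Gaussian processes. The main theorem is stated and proved in Section 4.

The letters $c$ and $C$ stand for positive finite constants which may change from line to line. Those that we refer to again in Section $i$ are written $c_{_{i,1}},c_{_{i,2}},\ldots$ We write $\|\cdot\|_p$ for the $L^p$-norm of a random variable. Moment bounds are asserted for all $p\ge2$. In them $C$ may depend on $p$, but the rate $c$ in a factor such as $e^{-cj}$ does not.

\section{Frequency bands and local times}

Fix a smooth function $\psi\ge0$, supported in $[0,1]$, with $\int\psi^2=2$. For $k\in\R$ put
\[
\tau_k=e^{-k/H},\qquad \psi_k(u)=e^{-k}\tau_k^{-1/2}\psi(u/\tau_k),
\]
and note that $e^k\tau_k=e^{-2\g k}$. Let $W$ be a white noise on $\R^2$. For an interval $A\subset\R$, which we call a \emph{band}, define
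\begin{equation}\label{Eq:rep}
X^A(t)=\int_{A\times\R}\big[\psi_k(t-z)-\psi_k(-z)\big]\,W(dk,dz).
\end{equation}
The $dz$-integral of the squared kernel is at most $Ce^{-2k}\min\{1,t^2/\tau_k^2\}$, so $X^\R$ is well defined. It has stationary increments and, by a change of variables, variance proportional to $t^{2H}$. We therefore take $X=X^\R$.

Disjoint bands give independent processes, and $X^A(t)$, $t\ge0$, involves only the noise in $\{z\le t\}$. The rescaled process
\[
(\Theta_sX)(t)=e^{-s}X(e^{s/H}t)
\]
has the representation (\ref{Eq:rep}) with a rescaled white noise, whose point $(k,z)$ corresponds to the point $(k-s,e^{s/H}z)$ of $W$.

For $k\ge0$ let
\[
Y_k(t)=\int_{[k,\infty)\times\R}\psi_s(t-z)\,W(ds,dz),\qquad X_k=X-Y_k=X^{(-\infty,k]}-Y_k(0).
\]
The process $X_k$ is smooth, and
\begin{equation}\label{Eq:H}
\|X_k'(t)\|_p\le Ce^{2\g k}\qquad(k\ge0).
\end{equation}
Let $\F_k$ be generated by the noise in $\{(s,z):s\le k\hbox{ or }z\le0\}$ and by the paths up to time $k$ of a sequence of auxiliary Brownian motions, independent of each other and of $W$. Then $X_k$ is $\F_k$-measurable. If $t\ge\tau_k$, then $Y_k(t)$ is independent of $\F_k$ and has variance $e^{-2k}=\tau_k^{2H}$. This is the form of local nondeterminism that we use.

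Let $\varphi$ be the standard normal density, $p_k(x)=e^k\varphi(e^kx)$ and $k(t)=H\log^+(1/t)$. For a bounded interval $I\subset\R_+$ put $I_k=I\cap[\tau_k,\infty)$ and
\[
M_k(x,I)=\int_Ip_{k\vee k(t)}\big(X_{k\vee k(t)}(t)-x\big)\,dt .
\]
For fixed $t$, the process $p_k(X_k(t)-x)$, $k\ge k(t)$, is a martingale. It\^o's formula and the stochastic Fubini theorem give, for $0\le j\le k$,
\begin{equation}\label{Eq:mart}
M_k(x,I)-M_j(x,I)=\int_{[j,k]\times\R_+}e^{-\g s}g_s(z,e^sx;I)\,W(ds,dz),
\end{equation}
where
\[
g_s(z,y;I)=e^{s/2}\int_0^1\varphi'\big(e^sX_s(z+\tau_su)-y\big)\,\psi(u)\,\I_{I_s}(z+\tau_su)\,du .
\]
In particular (\ref{Eq:mart}) is $\F_k$-measurable, as is $M_k(x,I_k)$. Since $e^{-|a|}\le C\int e^{-|u|}\varphi(a-u)\,du$, we have
\begin{equation}\label{Eq:N}
N_k(x,I):=\int_{I_k}e^k\exp\big(-e^k|X_k(t)-x|\big)\,dt\le C\int_\R e^{-|u|}M_k(x+e^{-k}u,I)\,du .
\end{equation}
By the Cauchy--Schwarz inequality, for every $m\ge0$,
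\begin{equation}\label{Eq:g}
\int\big|\partial_y^mg_k(z,y;I)\big|^2dz\le C_m\,N_k(e^{-k}y,I).
\end{equation}

\begin{lemma}\label{Lem:M}
Under $\P(\cdot\,|A)$, uniformly in $A\in\F_0$ with $\P(A)>0$, $x\in\R$ and $0\le j\le k$,
\[
\|M_k(x,I)\|_p\le C\big(|I|+|I|^{1-H}\big),\qquad
\|M_k(x,I)-M_j(x,I)\|_p\le Ce^{-\g j}\big(|I|+|I|^{1-H}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We always have $M_s(x,I)\le\int_I(e^s+t^{-H})\,dt$, so $\mu=\sup_{s\le k,\,x}\|M_s(x,I)\|_p$ is finite. By (\ref{Eq:mart})--(\ref{Eq:g}) and the Burkholder--Davis--Gundy (BDG) inequality,
\[
\|M_k(x,I)-M_j(x,I)\|_p\le Ce^{-\g j}\mu^{1/2}.
\]
Thus it suffices to prove the first bound, and by additivity we may assume $|I|\le1$. Take $j=H\log(1/|I|)$. Then $M_s\le C|I|^{1-H}$ for $s\le j$, and $e^{-2\g j}=|I|^{1-H}$. Hence $\mu\le C|I|^{1-H}+C(|I|^{1-H}\mu)^{1/2}$, which gives $\mu\le C|I|^{1-H}$.
\end{proof}

For integers $j,m\ge0$ define
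\[
\xi_j(y,I)=e^{\g j}\big(M_{j+1}-M_j\big)(e^{-j}y,I),\qquad Z_m(I)=\sum_{j<m}\partial_y^2\xi_j(0,I).
\]
Fix $0<\theta<\min\{1,\g\}$, with $\theta<\g-1$ if $\g>1$, and put
\[
|f|_*=\max_{m\le3}\,\sup_{y\in\R}\frac{|f^{(m)}(y)|}{(1+|y|)^\theta},\qquad
\xi_j^*(I)=\sup_{J\subset I}|\xi_j(\cdot,J)|_*,\qquad \langle I\rangle=|I|+|I|^{(1-H)/2},
\]
where $J$ runs over intervals. Sobolev's inequality on unit intervals gives
\begin{equation}\label{Eq:Sob}
|f|_*^p\le C\sum_{m\le4}\int_\R(1+|y|)^{-\theta p}\,|f^{(m)}(y)|^p\,dy .
\end{equation}

\begin{lemma}\label{Lem:xi}
Let $A\in\F_j$. Assume that, under $\P(\cdot\,|A)$, we have $\sup_{k,x}\|M_k(x,J)\|_p\le C_p\langle J\rangle$ for all $p$ and $J$. Then, under the same measure and for all $j'>j$,
\begin{gather}
\|\partial_y^m\xi_j(y,I)\|_p\le C_m\langle I\rangle^{1/2},\qquad \|\xi_j^*(I)\|_p\le C\langle I\rangle^{1/2},\label{Eq:xi}\\
\Big\|\max_{j\le m\le j'}\,\sup_{J\subset I}|Z_m(J)-Z_j(J)|\,\Big\|_p\le C\big((j'-j)\langle I\rangle\big)^{1/2}.\label{Eq:Z}
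\end{gather}
The constants depend on $A$ and $j$ only through the $C_p$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{Eq:mart})--(\ref{Eq:g}) and BDG. So does (\ref{Eq:Z}) for a fixed $J$, with $\langle J\rangle$ on the right. By (\ref{Eq:Sob}) with $p>1/\theta$, we also have $\big\||\xi_j(\cdot,J)|_*\big\|_p\le C\langle J\rangle^{1/2}$. Now $\xi_j$ and $Z_m$ are additive in $J$, and $\langle J\rangle\le\langle I\rangle(|J|/|I|)^{(1-H)/2}$. Kolmogorov's theorem for Banach-valued processes, with $p$ large, gives continuous versions and bounds the suprema over $J$.
\end{proof}

By Lemma \ref{Lem:M}, the assumption of Lemma \ref{Lem:xi} holds whenever $A\in\F_0$. We now obtain the expansion on which the paper rests.

\begin{proposition}\label{Prop:exp}
Almost surely, locally uniformly in $x$ and $I$,
\begin{equation}\label{Eq:exp}
L(x,I)=M_0(x,I)+\sum_{j\ge0}e^{-\g j}\xi_j(e^jx,I).
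\end{equation}
If $\g>1$, the series can be differentiated once in $x$, and $\partial_xL(x,t)$ is jointly continuous. Under the measures of Lemma \ref{Lem:M}, for $|I|\ge1$ and real $k\ge0$,
\begin{equation}\label{Eq:LM}
\|L(x,I)-M_k(x,I_k)\|_p\le C|I|^{1/2}e^{-\g k}.
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{Eq:xi}), $\xi_j^*(I)=O(1+j)$ a.s. The assertions on convergence and differentiation follow from the choice of $\theta$. For continuous $f$ with compact support, $\int f(x)M_k(x,I)\,dx$ tends to $\int_If(X(t))\,dt$ in $L^1$, so the sum is the local time. Finally, (\ref{Eq:LM}) follows from Lemma \ref{Lem:M} and $M_k(x,I\setminus I_k)\le C\tau_k^{1-H}=Ce^{-2\g k}$.
\end{proof}

We end this section with some deterministic bounds. Put
\[
\begin{array}{lll}
\Delta f(x)=f(x)-f(0),& w(r)=\min\{r,r^\theta\}&\hbox{ if }\g\le1,\\[2pt]
\Delta f(x)=f(x)-f(0)-xf'(0),\quad& w(r)=\min\{r^2,r\}&\hbox{ if }\g>1.
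\end{array}
\]
The operator $\Delta$ always acts on the space variable. Taylor's formula gives
\begin{equation}\label{Eq:Delta}
|\Delta f(y)|\le C|f|_*\,w(|y|),\qquad |f'(y)-f'(0)|\le C|f|_*\min\{|y|,|y|^\theta\}.
\end{equation}
If $\g=2$ and $e^{-m-1}\le|x|\le e^{-m}$, we expand the terms $j<m$ of (\ref{Eq:exp}) to third order and use (\ref{Eq:Delta}) for the others. This yields
\begin{equation}\label{Eq:crit}
\Big|\frac{\Delta(L-M_0)(x,I)}{x^2}-\frac{Z_m(I)}2\Big|\le C\sum_{j\ge0}e^{-|j-m|}\,\xi_j^*(I).
\end{equation}
Lastly, the norm of $p_{k(t)}$ in the H\"older space $C^\beta(\R)$ is at most $C(1+t^{-H(1+\beta)})$, which is locally integrable when $\beta<2\g$. Hence, with a non-random constant,
\begin{equation}\label{Eq:M0}
\|M_0(\cdot,I)\|_{C^\beta(\R)}\le C_\beta\qquad\hbox{for } I\subset[0,3]\hbox{ and }\beta<2\g .
\end{equation}

\section{Gaussian approximation of the local times}

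Define
\[
K_0(y)=\E\int_\R\Phi(a)\Phi(a+y)\,da,\qquad\hbox{where }\ \Phi(a)=\int_0^1\varphi'\big(a+X^{(-\infty,0]}(u)\big)\psi(u)\,du,
\]
and let $K(y)=\int_0^1e^{-2\g s}K_0(e^sy)\,ds$. The function $\Phi$ is the derivative of a positive Schwartz function, and $|\widehat\Phi(\lambda)|\le C|\lambda|e^{-\lambda^2/2}$. So $K_0$ and $K$ are covariance functions whose spectral densities are nonzero and have all moments. In particular,
\begin{equation}\label{Eq:K}
K'(0)=0,\qquad K''(0)<0,\qquad K(0)-K(y)\ge c\min\{y^2,1\}.
\end{equation}

In this section $I$ is a fixed interval with $|I|\ge1$. Norms are taken under any measure $\P(\cdot\,|A)$, $A\in\F_0$, for which (\ref{Eq:H}) holds for $t\in I$. The constants depend on $A$ and $I$ only through those in (\ref{Eq:H}). Put $\ell_j=M_j(0,I_j)$, which is $\F_j$-measurable.

\begin{proposition}\label{Prop:couple}
There are i.i.d. centered stationary Gaussian processes $\Xi_0,\Xi_1,\ldots$ with covariance $K$, such that $\Xi_j$ is $\F_{j+1}$-measurable and independent of $\F_j$, and
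\[
\big\|\,|\xi_j(\cdot,I)-\ell_j^{1/2}\,\Xi_j|_*\big\|_p\le C|I|^{1/2}e^{-cj}.
\]
They are functions of the auxiliary Brownian motions and of the noise in $\{z\le\sup I\}$. If $I\subset[2,\infty)$, the sequence is independent of the $\sigma$-field generated by $\F_0$ and the noise in $\{z\le1\}$.
\end{proposition}

The proof depends on a law of large numbers for the bracket of (\ref{Eq:mart}).

\begin{lemma}\label{Lem:LLN}
For $k\ge0$ and $|y|,|y'|\le3e^{k/2}$,
\[
\Big\|\int g_k(z,y;I)\,g_k(z,y';I)\,dz-L(0,I)K_0(y-y')\Big\|_p\le C|I|e^{-ck}.
\]
\end{lemma}

\begin{proof}
By (\ref{Eq:g}) we may assume that $k$ is large. Put $x=e^{-k}y$, $j=(1+H)k/2$ and $l=k-j$, so that $e^k\tau_j=e^{-\g k}$. The $dz$-integral equals $\iint\psi(u)\psi(u')\,U\,du\,du'$, where, with $t'=t+\tau_k(u'-u)$,
\[
U=e^k\int_{\{t:\ t,t'\in I_k\}}F\Big(e^k\big(X_k(t)-x\big),\ e^k\big(X_k(t')-X_k(t)\big)\Big)\,dt
\]
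and $F(a,b)=\varphi'(a)\varphi'(a+b+y-y')$. Note that $|F|+|\partial_bF|\le Ce^{-3|a|}$. We restrict the integral to $I'=\{t:t,t'\in I_j\}$, which changes $U$ by $O(e^{-\g k})$.

Given $\F_j$, the integrand at $t$ depends only on the noise with $t-2\tau_j\le z\le t+\tau_j$. Cut $I'$ into consecutive intervals of length $3\tau_j$, the last one possibly shorter, and let $U_i$ be their contributions. The $U_i$ with even $i$ are conditionally independent, and so are those with odd $i$. Also $|U_i|\le Ce^{-\g k}$ and $\sum|U_i|\le CN_k(x,I)$. Symmetrization and Khintchine's inequality give
\begin{equation}\label{Eq:conc}
\|U-\E(U|\F_j)\|_p\le C\Big\|\Big(\sum U_i^2\Big)^{1/2}\Big\|_p\le C|I|^{1/2}e^{-\g k/2}.
\end{equation}

Next we compute $\E(U|\F_j)$. The arguments of $F$ are $\alpha+\zeta$ and $b(t)+\zeta'$, where
\[
\alpha=e^k\big(X_j(t)-x\big),\qquad b(t)=e^k\big(X_j(t')-X_j(t)\big),
\]
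and $(\zeta,\zeta')$ is a centered Gaussian vector independent of $\F_j$. Both $\zeta$ and $\zeta+\zeta'$ have variance $\sigma^2=e^{2l}-1$. By scaling, $\zeta'$ has the law of $X^{[-l,0]}(u'-u)$. Hence ${\rm Cov}(\zeta,\zeta')=-\frac12{\rm Var}\,\zeta'=O(1)$, and $\zeta'=\rho\zeta+\zeta''$ with $|\rho|\le C\sigma^{-2}$ and $\zeta''$ independent of $\zeta$. The standard deviations of $\zeta''$ and of $\zeta_\infty=X^{(-\infty,0]}(u'-u)$ differ by $O(e^{-cl})$. [Expectations involving $\zeta_\infty$ refer to its law under $\P$.] The conditional mean of $F$ is
\[
\int_\R\sigma^{-1}\varphi\Big(\frac{a-\alpha}\sigma\Big)\,\E_{\zeta''}F\big(a,\ b(t)+\rho(a-\alpha)+\zeta''\big)\,da .
\]
The inner expectation differs from $\E F(a,\zeta_\infty)$ by at most $Ce^{-3|a|}\big(|b(t)|+\sigma^{-2}|a-\alpha|+e^{-cl}\big)$. Moreover,
\begin{align*}
\sigma^{-1}\varphi\Big(\frac{a-\alpha}\sigma\Big)\Big(1+\frac{|a-\alpha|}\sigma\Big)&\le Ce^{-l}\,e^{|a|}\exp(-e^{-l}|\alpha|),\\
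\Big|\sigma^{-1}\varphi\Big(\frac{a-\alpha}\sigma\Big)-e^{-l}\varphi(e^{-l}\alpha)\Big|&\le Ce^{-2l}\,e^{2|a|}\exp(-e^{-l}|\alpha|).
\end{align*}
Multiplying by $e^k$ and integrating in $t$, we obtain
\begin{equation}\label{Eq:cond}
\begin{split}
&\Big|\E(U|\F_j)-M_j(x,I')\int\E F(a,\zeta_\infty)\,da\Big|\\
&\qquad\le C\int_{I'}e^j\exp\big(-e^j|X_j(t)-x|\big)\big(|b(t)|+e^{-cl}\big)\,dt .
\end{split}
\end{equation}
By (\ref{Eq:H}), $\|b(t)\|_p\le Ce^{-2\g l}$. For $r\ge1$ we have $|b|\le e^{-\g l}+e^{\g lr}|b|^r$. By (\ref{Eq:N}) and Lemma \ref{Lem:M}, the right side of (\ref{Eq:cond}) therefore has norm at most $C|I|(e^{-cl}+e^{j-\g lr})$. For $r$ large this is at most $C|I|e^{-ck}$.

Finally, $|M_j(x,I')-M_j(x,I_j)|\le e^j\tau_k$, and for $s=k/8$ we have
\[
|M_s(x,I_s)-M_s(0,I_s)|\le |I|\,e^{2s}|x|\le3|I|e^{-k/4}.
\]
Three applications of (\ref{Eq:LM}) give $\|M_j(x,I')-L(0,I)\|_p\le C|I|e^{-ck}$. Since the integral of $\int\E F(a,\zeta_\infty)\,da$ against $\psi(u)\psi(u')\,du\,du'$ is $K_0(y-y')$, the lemma follows from (\ref{Eq:conc}) and (\ref{Eq:cond}).
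\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:couple}]
Let $\beta\in(0,1/2)$ be small, and let $y_1,\ldots,y_D$ be a grid of mesh $e^{-\beta j}$ in $[-e^{\beta j},e^{\beta j}]$. By (\ref{Eq:mart}), $(\xi_j(y_i,I))_{i\le D}$ is the terminal value of a continuous martingale $\mathcal M_s$, $j\le s\le j+1$. Write its bracket as $\int R_s\,ds$, and let $\Pi_s$ be the projection onto the range of $R_s$. With $D$ auxiliary Brownian motions $B'$, put
\[
dB_s=R_s^{-1/2}\Pi_s\,d\mathcal M_s+({\rm Id}-\Pi_s)\,dB_s' .
\]
By L\'evy's theorem $B$ is an $(\F_s)$-Brownian motion, and $d\mathcal M_s=R_s^{1/2}dB_s$. Let $\overline R_s$ be the matrix with entries $e^{-2\g(s-j)}K_0\big(e^{s-j}(y_i-y_{i'})\big)$. The Gaussian vector $\int_j^{j+1}\overline R_s^{1/2}dB_s$ is independent of $\F_j$ and has covariance $K(y_i-y_{i'})$. Using the increments on $[j,j+1]$ of the other auxiliary motions, we extend it to a process $\Xi_j$ with covariance $K$.

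If $I\subset[2,\infty)$, then $g_s(z,\cdot\,;I)=0$ for $z<1$. So $B$ remains a Brownian motion when the noise in $\{z\le1\}$ is added to the filtration. This proves the assertions on measurability and independence.

Put $f=\xi_j(\cdot,I)-\ell_j^{1/2}\Xi_j$. The inequality of Powers and St\o rmer (1970) says that, for nonnegative definite matrices, $\|R^{1/2}-\overline R^{1/2}\|_{\rm HS}^2$ is at most the trace norm of $R-\overline R$. The latter is at most the sum of the absolute values of the entries. Hence BDG, Lemma \ref{Lem:LLN} and (\ref{Eq:LM}) give
\[
\|f(y_i)\|_p\le CD\,|I|^{1/2}e^{-cj}\le C|I|^{1/2}e^{-\beta j},
\]
provided $\beta$ is small enough.

By (\ref{Eq:xi}), $\|f^{(m)}(y)\|_p\le C_m|I|^{1/2}$ for all $m$ and $y$. So the last bound holds for all $|y|\le e^{\beta j}$. On this interval we apply the inequality
\[
\sup\|f'\|_p\le2h^{-1}\sup\|f\|_p+h\sup\|f''\|_p\qquad(0<h\le1)
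\]
four times, and get $\|f^{(m)}(y)\|_p\le C|I|^{1/2}e^{-\beta j/16}$ for $m\le4$. It remains to use (\ref{Eq:Sob}) with $p\ge2/\theta$. The range $|y|>e^{\beta j}$ contributes at most $C|I|^{1/2}e^{-\beta\theta j/2}$ to the norm.
\end{proof}

\section{Rate of escape of the favourite points}

We now state our main result. The case $H=1/2$ of (i) is due to Bass and Griffin (1985) for $a<1$, and to Bass (2023) for $a>1$.

\begin{theorem}\label{Th:main}
Let $X$ be a fractional Brownian motion in $\R$ of index $H\in(0,1)$. Almost surely, the following statements hold for every choice of $v(t)\in V(t)$.
\begin{itemize}
\item[(i)] If $H>1/5$ and $\kappa=\min\big\{1,\frac{5H-1}{2H}\big\}$, then
\[
\liminf_{t\to\infty}\frac{|v(t)|}{t^H(\log t)^{-a}}=\begin{cases}0&\hbox{if }a<1/\kappa,\\ \infty&\hbox{if }a>1/\kappa.\end{cases}
\]
\item[(ii)] If $H=1/5$, then
\[
\liminf_{t\to\infty}\ e^{(\log t)^a}\,|v(t)|=\begin{cases}0&\hbox{if }a<2,\\ \infty&\hbox{if }a>2.\end{cases}
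\]
\item[(iii)] If $H<1/5$, then $V(t)=\{0\}$ for an unbounded set of times $t$.
\end{itemize}
In particular, $|v(t)|\to\infty$ if and only if $H>1/5$.
\end{theorem}

The proof needs a zero-one law and two Gaussian estimates. The zero-one law is obtained as in Tudor and Xiao (2007, Section 3).

\begin{lemma}\label{Lem:01}
An event determined by $X$ and invariant under all $\Theta_s$ has probability $0$ or $1$. If $\P\{X\in E\}>0$, then a.s. $\Theta_iX\in E$ for infinitely many integers $i\ge1$.
\end{lemma}

\begin{proof}
The transformation of Lamperti (1962) turns the $\Theta_s$ into the shifts of the stationary Gaussian process $e^{-Hu}X(e^u)$. Its covariance tends to $0$, so it is mixing [Maruyama (1949)]. Both claims follow from ergodicity.
\end{proof}

\subsection{Two Gaussian estimates}

Let $\Xi_j$ be i.i.d. centered stationary Gaussian processes with covariance $K$, and put
\[
\Gamma_m(x)=\sum_{0\le j<m}e^{-\g j}\,\Xi_j(e^jx),\qquad\Gamma=\Gamma_\infty .
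\]
These processes are stationary. As in Sinai (1992) and Molchan (2017), we shall count the points at which they lie below a tangent. As in Aurzada and Dereich (2013), we move barriers by a change of measure. Namely, suppose that $(\Xi_j)\in A$ implies $(\Xi_j+d_jK)\in A'$ for given numbers $d_j$. Since $K$ has squared Cameron--Martin norm $K(0)$, H\"older's inequality gives
\begin{equation}\label{Eq:CM}
\P(A)\le\P(A')^{1-\eta}\exp\Big(\frac{K(0)}{2\eta}\sum_jd_j^2\Big),\qquad0<\eta<1 .
\end{equation}

\begin{lemma}\label{Lem:up}
Let $\g<2$ and $\lambda\in\R$, with $\lambda=0$ if $\g>1$. As $n\to\infty$, uniformly in $\lambda$ and $r\in[e^{-n},1]$,
\[
\P\Big\{\Delta\Gamma(x)\le\lambda x+|x|^\g/n\ \hbox{ for all }e^{-n}\le|x|\le r\Big\}\le r^{-1}e^{-\kappa n+o(n)} .
\]
\end{lemma}

\begin{proof}
Take $d_j=C/n$ for $j\le n$, and $d_j=0$ otherwise. By (\ref{Eq:K}), for $C$ large this shift lowers $\Delta\Gamma(x)$ by at least $2|x|^\g/n$ when $e^{-n}\le|x|\le1$. By (\ref{Eq:CM}), it suffices to treat the event $A'$ in which $|x|^\g/n$ is replaced by $-|x|^\g/n$. Let $\mathcal Y$ be the set of $y\in[0,r]$ for which $\Gamma(y+\cdot)$ satisfies $A'$. By stationarity, $r\,\P(A')=\E|\mathcal Y|$.

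Suppose $y,y'\in\mathcal Y$ and $y'-y\ge e^{-n}$. Add the inequality for $y$ at $x=y'-y$ to that for $y'$ at $x=y-y'$. If $\g\le1$ we get a contradiction, so $|\mathcal Y|\le e^{-n}$. If $\g>1$ we get $\Gamma'(y)-\Gamma'(y')\ge2e^{-(\g-1)n}/n$. Considering a maximal $e^{-n}$-separated subset of $\mathcal Y$, we find
\[
|\mathcal Y|\le2e^{-n}\Big(1+ne^{(\g-1)n}\sup_{[0,1]}|\Gamma'|\Big).
\]
The supremum is integrable, and the lemma follows.
\end{proof}

\begin{lemma}\label{Lem:low}
Let $1<\g<2$ and $\eta>0$. For $m$ large there is a set $A$ with $\P\{(\Xi_0,\ldots,\Xi_{m-1})\in A\}\ge e^{-(\kappa+\eta)m}$ and the following property. If $n=Nm$ and $(\Xi_{im},\ldots,\Xi_{im+m-1})\in A$ for all $0\le i<N$, then
\begin{equation}\label{Eq:margin}
\Delta\Gamma_n(x)\le Cw(|x|)-c\sum_{j<n}e^{-\g j}w(e^j|x|)\qquad\hbox{for all }|x|>e^{-n},
\end{equation}
where $c$ and $C$ do not depend on $N$.
\end{lemma}

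\begin{proof}
There is a constant $C$ such that, for every $m$, with probability at least $1/2$ we have $|\Gamma_m(x)|\le C(1+|x|)$ for all $x$. On this event, let $\lambda\in[0,1]$ and let $y$ maximize $\Gamma_m(x)-x^2+\lambda x$. Then $|y|\le c_{_{4,1}}$ and $\lambda=2y-\Gamma_m'(y)$. Moreover,
\begin{equation}\label{Eq:tangent}
\Gamma_m(y+x)-\Gamma_m(y)-x\Gamma_m'(y)\le c_{_{4,2}}\,w(|x|)\qquad\hbox{for all }x .
\end{equation}
Indeed, the left side is at most $x^2$ by maximality, and at most $C|x|$ for $|x|\ge1$ by the growth bound. The constants do not depend on $m$.

Let $\mathcal Y$ be the set of all $y\in[-c_{_{4,1}},c_{_{4,1}}]$ satisfying (\ref{Eq:tangent}). On our event, its image under $y\mapsto2y-\Gamma_m'(y)$ contains $[0,1]$, so $\int_{\mathcal Y}|2-\Gamma_m''|\ge1$. Let $A^0$ be the event (\ref{Eq:tangent}) with $y=0$. By stationarity and H\"older's inequality,
\[
\tfrac12\le2c_{_{4,1}}\,\E\big(\I_{A^0}|2-\Gamma_m''(0)|\big)\le C_p\,e^{(2-\g)m}\,\P(A^0)^{1-1/p}.
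\]
Thus $\P(A^0)\ge e^{-\kappa m-o(m)}$.

Now shift by $d_j=C(\I_{\{j=0\}}+e^{-(\g-1)(m-j)})$, $j<m$. The sum $\sum d_j^2$ is bounded in $m$. For $|x|\le1$ we have $\sum_{j<m}e^{-j}\min\{e^{2j}x^2,1\}\ge ce^{-m}w(e^m|x|)$. By (\ref{Eq:K}), for $C$ large the shift maps $A^0$ into the set $A$ defined by
\[
\Delta\Gamma_m(x)\le\begin{cases}-w(|x|)-2(c_{_{4,2}}+1)\,e^{-\g m}w(e^m|x|)&\hbox{for }|x|\le1,\\ c_{_{4,2}}\,w(|x|)&\hbox{for }|x|>1 .\end{cases}
\]
By (\ref{Eq:CM}), $A$ has the required probability.

To prove (\ref{Eq:margin}), put $w_i=e^{-\g im}w(e^{im}|x|)$. The sum in (\ref{Eq:margin}) is at most $C_m\sum_{i<N}w_i$. Suppose $e^{-(i+1)m}<|x|\le e^{-im}$ with $0\le i<N$. A block $i'\le i$ contributes at most $-w_{i'}$ to $\Delta\Gamma_n(x)$, and block $i$ contributes a further $-2(c_{_{4,2}}+1)w_{i+1}$. A block $i'>i$ contributes at most $c_{_{4,2}}w_{i'}$, and $\sum_{i'>i}w_{i'}\le2w_{i+1}$ for $m$ large. Hence $\Delta\Gamma_n(x)\le-\sum_{i'<N}w_{i'}$. If $|x|>1$, then $\sum_iw_i\le2w(|x|)$, and (\ref{Eq:margin}) holds as well.
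\end{proof}

\subsection{Escape from the origin}

\begin{proposition}\label{Prop:hit}
Let $\pi(n)=\P\big\{V(t)\cap[-e^{-n},e^{-n}]\ne\emptyset\hbox{ for some }t\in[1,2]\big\}$. As $n\to\infty$,
\[
\pi(n)\le e^{-\kappa n+o(n)}\ \hbox{ if }\g<2,\qquad\quad\pi(n)\le n^{-1/2+o(1)}\ \hbox{ if }\g=2 .
\]
\end{proposition}

\begin{proof}
Fix a small $\eta>0$ and put $\eps=e^{-n}$. Let $\Lambda=e^n$ and $k_0=\lceil\eta n\rceil$ if $\g<2$. Let $\Lambda=n$ and $k_0=\lceil n^\eta\rceil$ if $\g=2$. In this proof $c$ may depend on $\eta$. An event is \emph{negligible} if its probability is $O(\Lambda^{-b})$ for every $b$. We write $U\preceq U'$ if, for every $\eta'>0$, we have $U\le\Lambda^{\eta'}U'$ outside a negligible event, simultaneously for all values of the parameters shown.

Cover $[1,2]$ by $\lceil\Lambda^\eta\rceil$ intervals $J=[t_0,t_0+h]$ with $h=\Lambda^{-\eta}$. Fix one of them, apply Proposition \ref{Prop:couple} to $I=[0,t_0]$, and put $\ell=\ell_{k_0}$. By that proposition, (\ref{Eq:xi}), (\ref{Eq:LM}) and Markov's inequality,
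\begin{gather}
\xi_j^*([0,3])\preceq1+j,\qquad\xi_j^*(J)\preceq(1+j)\,h^{(1-H)/4}\qquad(j\ge0),\label{Eq:a}\\
|\xi_j(\cdot,I)-\ell^{1/2}\Xi_j|_*\preceq(1+j)\,e^{-ck_0}\qquad(j\ge k_0).\label{Eq:b}
\end{gather}
We shall also use the elementary bound
\begin{equation}\label{Eq:sum}
\sum_{j\ge0}(1+j)\,e^{-\g j}w(e^jr)\le Cn^2r^\g\qquad(\eps\le r\le1).
\end{equation}

From now on we work on the event $E_J$ that $V(t)$ meets $[-\eps,\eps]$ for some $t\in J$, and $t$ denotes such a time. We use (\ref{Eq:exp}), (\ref{Eq:Delta}), (\ref{Eq:M0}) and (\ref{Eq:a}). If $\g\le1$, they show that the oscillation of $L(\cdot,t)$ on $[-\eps,\eps]$ is $\preceq n^2\eps^\g$. If $\g>1$, they show that the oscillation of $\partial_xL(\cdot,t)$ there is $\preceq n^2\eps^{\g-1}$; and this derivative vanishes at the favourite point. In both cases
\begin{equation}\label{Eq:near}
L^*(t)-L(0,t)\preceq n^2\eps^\g,\qquad
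\Delta L(x,t)\preceq n^2\big(\eps^\g+\I_{\{\g>1\}}|x|\eps^{\g-1}\big)\quad(x\in\R).
\end{equation}
By the first bound, (\ref{Eq:LM}) and $L(0,J)\preceq h^{1-H}$, we have $|L^*(t)-\ell|\preceq\Lambda^{-c}$. The occupation formula gives $1\le2L^*(t)\sup_{[0,3]}|X|$. Hence $1\preceq\ell$ on $E_J$.

\emph{The case $\g<2$.} Consider $\eps^{1-\eta}\le|x|\le e^{-2k_0}$, and call a quantity \emph{small} if its absolute value is $\preceq e^{-cn}|x|^\g$ in this range. By (\ref{Eq:near}), $\Delta L(x,t)$ is bounded above by a small quantity. By (\ref{Eq:a}), (\ref{Eq:sum}) and $|\Delta M_0(x,[t_0,t])|\le Ch|x|^\g$, the quantity $\Delta L(x,[t_0,t])$ is small.

Next consider the contribution to $\Delta L(x,I)$ of $M_0$ and of the terms $j<k_0$ in (\ref{Eq:exp}). For $M_0$ we use (\ref{Eq:M0}) with some $\beta>\g$. If $\g<1$, the other terms contribute $\preceq e^{(1-\g)k_0}|x|$, which is small. If $\g\ge1$, they contribute $\preceq e^{(2-\g)k_0}x^2$ after their tangents at $0$ are subtracted, which is also small. So the whole contribution is small, except that for $\g=1$ it contains the linear term $x\,\partial_xM_{k_0}(0,I)$. In that term we may replace $I$ by $I_{k_0}$, at a cost of $C|x|\int_0^{\tau_{k_0}}s^{-2/3}ds$, which is small. The slope is then $\F_{k_0}$-measurable.

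By (\ref{Eq:b}) and (\ref{Eq:sum}), the terms $j\ge k_0$ contribute $\ell^{1/2}e^{-\g k_0}\Delta\widetilde\Gamma(e^{k_0}x)$ plus a small quantity. Here $\widetilde\Gamma$ is the copy of $\Gamma$ built from $(\Xi_{k_0+j})_{j\ge0}$, and it is independent of $\F_{k_0}$. Thus on $E_J$, outside a negligible event,
\[
\Delta\widetilde\Gamma(y)\le\lambda y+e^{-cn}|y|^\g\qquad\hbox{for }\ e^{k_0}\eps^{1-\eta}\le|y|\le e^{-k_0},
\]
where $\lambda$ is $\F_{k_0}$-measurable and vanishes unless $\g=1$. We condition on $\F_{k_0}$, apply Lemma \ref{Lem:up} and sum over $J$. This gives $\pi(n)\le e^{-(\kappa-4\eta)n+o(n)}$.

\emph{The case $\g=2$.} The right side of (\ref{Eq:crit}), for the interval $[0,3]$, has bounded moments. So it is $\preceq1$ for $m\le n$. Taking $x=e^{-m}$ in (\ref{Eq:near}) and using (\ref{Eq:M0}), we get $Z_m([0,t])\preceq1$ for $m\le n/2$. By (\ref{Eq:Z}), $|Z_m([t_0,t])|\preceq h^{1/5}\sqrt m$ for these $m$, and $|Z_{k_0}(I)|\preceq k_0$. Let $S_i=\sum_{k_0\le j<k_0+i}\Xi_j''(0)$, a centered Gaussian random walk. By (\ref{Eq:b}), on $E_J$ and outside a negligible event,
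\[
S_i\le n^{2\eta}+n^{-\eta/6}\sqrt i\qquad\hbox{for all }i\le n/3 .
\]
We remove the last term by (\ref{Eq:CM}) with $d_{k_0+j}=Cn^{-\eta/6}(1+j)^{-1/2}$, $j\le n$, for which $\sum d_j^2\to0$. The classical bound $\P\{\max_{i\le n}S_i\le u\}\le C(1+u)n^{-1/2}$ then gives $\P(E_J)\le n^{-1/2+2\eta+o(1)}$. Hence $\pi(n)\le n^{-1/2+3\eta+o(1)}$.

In both cases we finish by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of the infinite limits in Theorem \ref{Th:main}]
If $\g<2$, take $n_i=a'\log i$ with $1/\kappa<a'<a$. If $\g=2$, take $n_i=i^{a'}$ with $2<a'<a$. Then $\sum\pi(n_i)<\infty$. By scaling and the Borel--Cantelli lemma, a.s. for all large $i$ we have $|v(t)|>2^{iH}e^{-n_i}$ throughout $[2^i,2^{i+1}]$. This gives both limits.
\end{proof}

\subsection{Returns to the origin when $H\ge1/3$}

Here $\kappa=1$, and it is enough to look at deterministic times. We differentiate an expected maximum, in the spirit of Molchan (1999).

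\begin{proof}[Proof of the zero limit in Theorem \ref{Th:main} for $H\ge1/3$]
The local time vanishes off the range of $X$. So (\ref{Eq:exp}), (\ref{Eq:xi}) and (\ref{Eq:M0}) show that, for some $\beta>0$, the $C^\beta(\R)$-norm of $L(\cdot,I)$ has all moments, uniformly in $I\subset[0,1]$.

For $0<\delta<1$ put $D_\delta=L^*([0,1])-L^*([\delta,1])$. If $D_\delta>0$, then every point of $V(1)$ has positive local time on $[0,\delta]$, so $V(1)\subset X([0,\delta])$. By scaling and stationarity of increments,
\[
\E D_\delta=\big(1-(1-\delta)^{1-H}\big)\,\E L^*(1)\ge4c_{_{4,3}}\delta .
\]
Also $0\le D_\delta\le L^*(\delta)$, so $\|D_\delta\|_p\le C\delta^{1-H}$. H\"older's inequality gives
\begin{equation}\label{Eq:D}
\P\{D_\delta\ge3c_{_{4,3}}\delta\}\ge\delta^{H+o(1)}\qquad(\delta\to0).
\end{equation}

We next localize $D_\delta$ in a band. By the H\"older bound, $L^*(I)$ differs from $\sup_x\int_Ip_k(X(t)-x)\,dt$ by $O(e^{-\beta k})$ in $L^p$. This functional of $X$ is Lipschitz for the uniform norm, with constant $e^{2k}$. By Dudley's entropy bound, $\big\|\sup_{[0,1]}|X-X^{[-R,R]}|\big\|_p\le Ce^{-cR}$. Taking $k$ to be a small multiple of $R$, we obtain a function $D_{\delta,R}$ of $X^{[-R,R]}$ with $\|D_\delta-D_{\delta,R}\|_p\le Ce^{-cR}$.

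Fix a small $\eta>0$ and take $s_i=i^{1+\eta}$, $R_i=i^{\eta/2}$ and $\delta_i=i^{-(1-\eta)/H}$. We evaluate $D_{\delta_i}$ and $D_{\delta_i,R_i}$ on $\Theta_{s_i}X$. The probabilities that they differ by more than $c_{_{4,3}}\delta_i$ are summable. For large $i$ the bands $[-s_i-R_i,-s_i+R_i]$ are disjoint. Hence the events $\{D_{\delta_i,R_i}\ge2c_{_{4,3}}\delta_i\}$ are independent, and by (\ref{Eq:D}) their probabilities are at least $1/i$. It follows that a.s. $D_{\delta_i}>0$ infinitely often. Moreover, a.s. $\sup_{[0,\delta_i]}|\Theta_{s_i}X|\le\delta_i^H\log i$ for all large $i$. So for infinitely many of the times $t_i=e^{s_i/H}$,
\[
|v(t_i)|\le t_i^H\,i^{-(1-\eta)}\log i .
\]
Since $\log t_i=i^{1+\eta}/H$ and $\eta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Returns to the origin when $H<1/3$}

Now $\g>1$, and the closest returns occur at random times. We hold the low frequencies near $0$ for a long time $T$, and then briefly near $1$ and near $-1$. This makes the slope of the local time at $0$ change sign. Meanwhile we condition the high frequencies so that the local time stays below its tangent.

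\medskip
\emph{The low frequencies.} Let $T$ be large, $T_1=T+T^{3/4}$ and $T_2=T+3T^{3/4}$. Put
\[
\Psi=\int_{-1}^0\psi_k\,dk,\qquad f=\frac{\I_{[T,T_1]}-\I_{[T_1,T_2]}}{\int\Psi},\qquad h=\Psi*f .
\]
The functions $h$ and $h'$ are bounded uniformly in $T$. Also $h(0)=0$, and $h=\I_{[T,T_1]}-\I_{[T_1,T_2]}$ outside a set of bounded measure. Define
\begin{align*}
\Omega_T&=\Big\{\sup_{[0,2T]}\big|(X^{[-T,0]})'-h'\big|\le T^{-2},\ \ |Y_0(0)-Y_T(0)|\le T^{-1}\Big\},\\
\Omega_T'&=\Big\{\sup_{[0,2T]}\big|(X^{(-\infty,-T]})'\big|\le T^{-2},\ \ |Y_T(0)|\le T^{-1}\Big\}.
\end{align*}
These are independent events of $\F_0$. The first depends only on the band $[-T,T]$, and $\P(\Omega_T')\to1$. For $T$ large,
\begin{equation}\label{Eq:Om}
\P(\Omega_T)\ge e^{-T^4}.
\end{equation}
To see this, note that $U=(X^{[-T,0]})'$ has bounded variance and $\|U(t)-U(s)\|_2\le C|t-s|$. For such a Gaussian process, Talagrand (1995, Lemma 2.2) gives
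\[
\P\Big\{\sup_{s,t\in[0,2T]}|U(t)-U(s)|\le u\Big\}\ge e^{-CT/u}\qquad(0<u\le1).
\]
By \v Sid\'ak (1967), a symmetric slab and a symmetric convex set are positively correlated under a centered Gaussian law. Hence $\P\{\sup_{[0,2T]}|U|\le T^{-2}\}\ge e^{-CT^3}$. Shifting $W$ by $\I_{[-1,0]}(k)f(z)$ adds $h'$ to $U$. By the Cameron--Martin formula and symmetry, centering the ball at $h'$ costs at most a factor $e^{-CT}$. The second condition in $\Omega_T$ is independent of the first and has probability at least $c/T$. This proves (\ref{Eq:Om}).

Let $\P_T=\P(\cdot\,|\,\Omega_T\cap\Omega_T')$. Under $\P_T$ we have $|X_0-h|\le6/T$ and $|X_0'|\le C$ on $[0,2T]$. We use (\ref{Eq:M0}) for the time interval $[0,1]$. It follows that, for $t\in[T,T_2]$, the function $M_0(\cdot,t)-T\varphi$ and its first two derivatives are $O(T^{3/4})$ uniformly on $\R$. Since $\varphi(0)-\varphi(x)\ge c\min\{x^2,1\}$,
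\begin{equation}\label{Eq:conc0}
\Delta M_0(x,t)\le-cT^{7/8}w(|x|)\qquad\hbox{for }|x|\le T^{1/8},\ t\in[T,T_2].
\end{equation}
Similarly,
\begin{equation}\label{Eq:slope}
\partial_xM_0(0,T_1)=\varphi(1)T^{3/4}+O(1),\qquad\partial_xM_0(0,T_2)=-\varphi(1)T^{3/4}+O(1).
\end{equation}
On $[2,T]$ the process $X_k-X_0$ is independent of $\F_0$. So (\ref{Eq:H}) holds there under $\P_T$, uniformly in $T$. Let $(\Xi_j)$ be given by Proposition \ref{Prop:couple} for $I=[2,T]$.

\medskip
\emph{The high frequencies.} Fix a small $\eta>0$. We choose integers $0=j_0<\cdots<j_N=n$ and events $A_i$, $i<N$, such that $A_i$ depends only on $(\Xi_j)_{j_i\le j<j_{i+1}}$ and has probability at least $q$. The number $q>0$ does not depend on $N$. We put $G=\bigcap_{i<N}A_i$ and also fix a radius $\rho$. There are three cases.
\begin{itemize}
\item[(a)] $1<\g<2$. Take $m$ and the events $A_i$ from Lemma \ref{Lem:low}, with $j_i=im$. Let $T=n^{1/5}$ and $\rho=e^{-(1-\eta)n}$. By (\ref{Eq:Om}), $\P(\Omega_T\cap G)\ge e^{-(\kappa+2\eta)n}$ for $N$ large.

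\item[(b)] $\g=2$. Let $S_k=\sum_{j<k}\Xi_j''(0)$, $j_i=m^{2i}-1$ and
\[
A_i=\Big\{\max_{j_i\le k\le j_{i+1}}(S_k-S_{j_i})\le m^i,\quad S_{j_{i+1}}-S_{j_i}\le-2m^{i+1}\Big\}.
\]
Embedding $S$ in a Brownian motion and using the reflection principle, we get $\P(A_i)\ge c/m=:q$, with $c$ independent of $i$ and $m\ge2$. On $G$,
\begin{equation}\label{Eq:walk}
S_k\le2-\sqrt k/m\qquad(k\le n).
\end{equation}
Let $T=(\log n)^{1/5}$ and $\rho=e^{-n}$. We fix $m$ so large that $\P(\Omega_T\cap G)\ge n^{-1/2-2\eta}$ for $N$ large.

\item[(c)] $\g>2$. Take $N=0$, so that $G$ is the sure event, and $\rho=0$. Here $T$ is a free parameter.
\end{itemize}
Let $\Q=\P_T(\cdot\,|\,G)$. The event $G$ may be rare, but our moment bounds survive the conditioning.

\begin{lemma}\label{Lem:Q}
Under $\Q$, (\ref{Eq:xi}) holds for all $j$, and (\ref{Eq:Z}) holds for $(j,j')=(j_i,j_{i+1})$. Moreover, with $\sigma=L(0,[2,T])^{1/2}$,
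\begin{gather*}
\|\sigma^2-\varphi(0)T\|_p\le CT^{1/2},\qquad\big\|\,|\xi_j(\cdot,[2,T])-\sigma\,\Xi_j|_*\big\|_p\le CT^{1/2}e^{-cj},\\
\Big\|\sup_{[0,2T]}|X|\Big\|_p\le C\log T .
\end{gather*}
The constants do not depend on $T$, $N$, $i$ or $j$.
\end{lemma}

\begin{proof}
Let $\Q_i=\P_T(\cdot\,|\,A_0\cap\cdots\cap A_{i-1})$, so that $\Q_N=\Q$. The event $A_i$ belongs to $\F_{j_{i+1}}$ and is independent of $\F_{j_i}$. This has two consequences. First, $\Q\le q^{-1}\Q_i$ on $\F_{j_{i+1}}$. Second, $\Q_i\le q^{-(j+1)}\P_T$ on $\F_{j+1}$, for all $i$ and $j$.

Suppose $U_j$ is $\F_{j+1}$-measurable and all its moments under $\P_T$ satisfy $\|U_j\|_p\le Cbe^{-cj}$ for some number $b$. Using the second consequence with a large exponent, we get
\begin{equation}\label{Eq:transfer}
\|U_j\|_p\le Cbe^{-cj/2}\qquad\hbox{under every }\Q_i .
\end{equation}
Apply this to $M_k(x,J)-M_j(x,J)$, $j\le k\le j+1$, and sum over $j$. By Lemma \ref{Lem:M} and the deterministic bound on $M_0$, we get $\|M_k(x,J)\|_p\le C\langle J\rangle$ under $\Q_i$. So Lemma \ref{Lem:xi} applies to $\Q_i$ for $j\ge j_i$. The first consequence carries its conclusions to $\Q$, block by block. For $j\ge n$ it applies to $\Q$ directly.

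The same summation gives $\|\sigma^2-\ell_j\|_p\le CT^{1/2}e^{-cj}$ under $\Q$, and $\ell_0=\varphi(0)T+O(1)$. The bound on $\xi_j-\sigma\Xi_j$ follows from (\ref{Eq:transfer}) and Proposition \ref{Prop:couple}, because $|\sigma-\ell_j^{1/2}|\le|\sigma^2-\ell_j|^{1/2}$ and $|\Xi_j|_*$ has bounded moments under $\Q$.

Finally, $X=X_0+\sum_j(Y_j-Y_{j+1})$. By Dudley's bound, $U_j=\sup_{[0,2T]}|Y_j-Y_{j+1}|$ satisfies $\|U_j\|_p\le Ce^{-j/2}\log T$ under $\P$. Under $\P_T$ the band $[0,\infty)$ is conditioned on two independent symmetric slabs, so by \v Sid\'ak's inequality the same bound holds. We apply (\ref{Eq:transfer}) once more.
\end{proof}

\begin{proposition}\label{Prop:return}
In each of the cases (a), (b) and (c), as $T\to\infty$,
\[
\Q\big\{V(t)\subset[-\rho,\rho]\ \hbox{ for some }t\in[T,2T]\big\}\to1 .
\]
\end{proposition}

\begin{proof}
All the bounds below hold with $\Q$-probability tending to $1$, by Lemma \ref{Lem:Q} and Markov's inequality. To begin with, $\sigma\asymp T^{1/2}$, $\sup_{[0,2T]}|X|\le T^{1/8}$, and
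\begin{equation}\label{Eq:crude}
\xi_j^*([0,2T])\le T^{3/5}(1+j)^{1/10}\qquad\hbox{for all }j\ge0 .
\end{equation}
Hence $|\partial_x(L-M_0)(0,t)|\le CT^{3/5}$ for $t\le2T$. By (\ref{Eq:slope}) and continuity, there is $t^*\in[T_1,T_2]$ with $\partial_xL(0,t^*)=0$. At this time $\Delta L(x,t^*)=L(x,t^*)-L(0,t^*)$. So it suffices to show that
\begin{equation}\label{Eq:goal}
\Delta L(x,t)<0\qquad\hbox{for all }\rho<|x|\le T^{1/8}\hbox{ and }t\in[T,T_2].
\end{equation}
We shall use $w(e^jr)\le e^{2j}w(r)$, and $w(e^jr)=e^jw(r)$ for $r\ge1$. In case (c), and in every case when $|x|\ge1$, (\ref{Eq:crude}) gives $|\Delta(L-M_0)(x,t)|\le CT^{3/5}w(|x|)$. Then (\ref{Eq:goal}) follows from (\ref{Eq:conc0}). It remains to treat $\rho<|x|<1$ in cases (a) and (b).

\emph{Case (a).} Put $e_j=\sup_{t\in[T,T_2]}|\xi_j(\cdot,t)-\sigma\Xi_j|_*$. Splitting $[0,t]$ at $2$ and $T$, we get $\|e_j\|_p\le C(T^{1/2}e^{-cj}+T^{3/8})$ under $\Q$. Let $j_*=\frac1{10}\log T$. Since $n=T^5$, we have $e_j\le T^{3/5}$ for $j\le j_*$, and $e_j\le T^{1/2-c}$ for $j_*<j<n$. We use these bounds for $j<n$, and (\ref{Eq:crude}) for $j\ge n$. With (\ref{Eq:conc0}) and (\ref{Eq:margin}), they give
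\begin{align*}
\Delta L(x,t)\le{}&\big(-cT^{7/8}+CT^{7/10}\big)w(|x|)+\big(-cT^{1/2}+CT^{1/2-c}\big)\sum_{j<n}e^{-\g j}w(e^j|x|)\\
&+CT^{3/5}\,n\,e^{-(\g-1)n}|x| .
\end{align*}
For $|x|>\rho$, the term $j=\lceil(1-\eta)n\rceil$ of the sum equals $e^{-(\g-1)j}|x|$, which dominates the last line for large $n$. This proves (\ref{Eq:goal}).

\emph{Case (b).} We have $\sum_j|\xi_j(\cdot,[2,T])-\sigma\Xi_j|_*\le T^{3/5}$. There are $N\le CT^5$ blocks. By (\ref{Eq:Z}) for the intervals $[0,2]$ and $[T,T_2]$, the increments of $Z_k([0,2])+Z_k([T,t])$ within block $i$ are at most $T^{2/5}m^{i+1}$, for all $i<N$ and $t\in[T,T_2]$. Summing over blocks and using (\ref{Eq:walk}), we get for $k\le n$
\[
Z_k([0,t])\le\sigma S_k+T^{3/5}+CT^{2/5}\sqrt{k+1}\le CT^{3/5}-c\sqrt{T(k+1)} .
\]
By (\ref{Eq:crit}), (\ref{Eq:conc0}) and (\ref{Eq:crude}), for $e^{-k-1}\le|x|\le e^{-k}$,
\[
x^{-2}\Delta L(x,t)\le-cT^{7/8}-c\sqrt{T(k+1)}+CT^{3/5}(k+1)^{1/10}.
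\]
The last term is $C\big(\sqrt{T(k+1)}\big)^{1/5}\big(T^{5/8}\big)^{4/5}$. By Young's inequality, the right side is negative for all $k$ when $T$ is large. This proves (\ref{Eq:goal}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Th:main}]
If $\g>2$, Proposition \ref{Prop:return} gives a fixed $T$ such that, with positive probability, $V(t)=\{0\}$ for some $t\in[T,2T]$. Lemma \ref{Lem:01} yields (iii).

Let $1<\g\le2$ and $s_i=i^{1+\eta}$. Let $n_i$ be the largest admissible value of $n$ not exceeding $(\log i)/(\kappa+2\eta)$ in case (a), or $i^{2/(1+4\eta)}$ in case (b). Let $T(i)$ and $\rho_i$ be the corresponding parameters. In both cases $T(i)\asymp(\log i)^{1/5}$. We perform the above construction for each $\Theta_{s_i}X$, using independent auxiliary Brownian motions for different $i$. Write $\Omega^i$ and $G^i$ for the resulting events $\Omega_{T(i)}$ and $G$. For large $i$, $\P(\Omega^i\cap G^i)\ge1/i$.

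We claim that the events $\Omega^i\cap G^i$ are pairwise independent for large $i$. Let $i<i'$, and note that $s_{i'}-s_i$ is much larger than $T(i')$.
\begin{itemize}
\item In the coordinates of $\Theta_{s_{i'}}X$, the event $\Omega^i\cap G^i$ depends only on the noise in $\{z\le1\}$ and on its own auxiliary motions. By the last assertion of Proposition \ref{Prop:couple}, $G^{i'}$ is independent of $\Omega^{i'}\cap\Omega^i\cap G^i$.
\item Both $\Omega^i$ and $\Omega^{i'}$ belong to the $\sigma$-field $\F_0$ of $\Theta_{s_i}X$, which is independent of $G^i$.
\item The events $\Omega^i$ and $\Omega^{i'}$ depend on disjoint bands.
\end{itemize}
Together these prove the claim.

Let $E_i$ be the part of $\Omega^i\cap G^i$ on which $\Theta_{s_i}X$ satisfies the event of Proposition \ref{Prop:return}. Since $\P(\Omega_T')\to1$, we have $\P(E_i)\ge\frac12\P(\Omega^i\cap G^i)$ for large $i$. Hence $\sum\P(E_i)=\infty$, and $\P(E_i\cap E_{i'})\le4\,\P(E_i)\P(E_{i'})$ for large $i\ne i'$. Under these two conditions, the lemma of Kochen and Stone (1964) gives $\P(E_i\hbox{ infinitely often})\ge1/4$.

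On $E_i$ there is a time $t$ with $\log t\asymp i^{1+\eta}$ and $\max_{x\in V(t)}|x|\le t^H\rho_i$. Put
\[
a_\eta=\frac{1-\eta}{(\kappa+2\eta)(1+\eta)}\ \hbox{ in case (a)},\qquad a_\eta=\frac2{(1+4\eta)(1+\eta)}\ \hbox{ in case (b)} .
\]
Thus, with positive probability, the lower limit in (i) or (ii) is $0$ for all $a<a_\eta$ and all choices of $v$. This event is invariant under the $\Theta_s$, so it has probability $1$ by Lemma \ref{Lem:01}. Letting $\eta\to0$ along a sequence completes the proof.
\end{proof}

\begin{remark}
By (\ref{Eq:D}), Proposition \ref{Prop:return} and scaling, both bounds in Proposition \ref{Prop:hit} are attained up to the $o(\cdot)$ terms. Because of those terms, our argument does not decide the boundary values $a=1/\kappa$ in (i) and $a=2$ in (ii).
\end{remark}

\begin{small}
\begin{thebibliography}{99}

\bibitem{AD} Aurzada, F. and Dereich, S. (2013). Universality of the asymptotics of the one-sided exit problem for integrated processes. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 49}, 236--251.

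\bibitem{B} Bass, R. F. (2023). The rate of escape of the most visited site of Brownian motion. {\it Electron. J. Probab.} {\bf 28}.

\bibitem{BES} Bass, R. F., Eisenbaum, N. and Shi, Z. (2000). The most visited sites of symmetric stable processes. {\it Probab. Theory Related Fields} {\bf 116}, 391--404.

\bibitem{BG} Bass, R. F. and Griffin, P. S. (1985). The most visited site of Brownian motion and simple random walk. {\it Z. Wahrsch. Verw. Gebiete} {\bf 70}, 417--436.

\bibitem{EK} Eisenbaum, N. and Khoshnevisan, D. (2002). On the most visited sites of symmetric Markov processes. {\it Stochastic Process. Appl.} {\bf 101}, 241--256.

\bibitem{ER} Erd\H os, P. and R\'ev\'esz, P. (1984). On the favourite points of a random walk. In {\it Mathematical Structures, Computational Mathematics, Mathematical Modelling} {\bf 2}, 152--157. Sofia.

\bibitem{GH} Geman, D. and Horowitz, J. (1980). Occupation densities. {\it Ann. Probab.} {\bf 8}, 1--67.

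\bibitem{HNX} Hu, Y., Nualart, D. and Xu, F. (2014). Central limit theorem for an additive functional of the fractional Brownian motion. {\it Ann. Probab.} {\bf 42}, 168--203.

\bibitem{JNNP} Jaramillo, A., Nourdin, I., Nualart, D. and Peccati, G. (2023). Limit theorems for additive functionals of the fractional Brownian motion. {\it Ann. Probab.} {\bf 51}.

\bibitem{KS} Kochen, S. and Stone, C. (1964). A note on the Borel--Cantelli lemma. {\it Illinois J. Math.} {\bf 8}, 248--251.

\bibitem{La} Lamperti, J. (1962). Semi-stable stochastic processes. {\it Trans. Amer. Math. Soc.} {\bf 104}, 62--78.

\bibitem{LS} Lifshits, M. A. and Shi, Z. (2004). The escape rate of favorite sites of simple random walk and Brownian motion. {\it Ann. Probab.} {\bf 32}, 129--152.

\bibitem{Ma} Marcus, M. B. (2001). The most visited sites of certain L\'evy processes. {\it J. Theoret. Probab.} {\bf 14}, 867--885.

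\bibitem{Mar} Maruyama, G. (1949). The harmonic analysis of stationary stochastic processes. {\it Mem. Fac. Sci. Kyushu Univ. Ser. A} {\bf 4}, 45--106.

\bibitem{M99} Molchan, G. M. (1999). Maximum of a fractional Brownian motion: probabilities of small values. {\it Comm. Math. Phys.} {\bf 205}, 97--111.

\bibitem{M17} Molchan, G. M. (2017). The inviscid Burgers equation with fractional Brownian initial data: the dimension of regular Lagrangian points. {\it J. Stat. Phys.} {\bf 167}, 1546--1554.

\bibitem{MR} Monrad, D. and Rootz\'en, H. (1995). Small values of Gaussian processes and functional laws of the iterated logarithm. {\it Probab. Theory Related Fields} {\bf 101}, 173--192.

\bibitem{PS} Powers, R. T. and St\o rmer, E. (1970). Free states of the canonical anticommutation relations. {\it Comm. Math. Phys.} {\bf 16}, 1--33.

\bibitem{Sid} \v Sid\'ak, Z. (1967). Rectangular confidence regions for the means of multivariate normal distributions. {\it J. Amer. Statist. Assoc.} {\bf 62}, 626--633.

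\bibitem{Sin} Sinai, Ya. G. (1992). Statistics of shocks in solutions of inviscid Burgers equation. {\it Comm. Math. Phys.} {\bf 148}, 601--621.

\bibitem{T} Talagrand, M. (1995). Hausdorff measure of trajectories of multiparameter fractional Brownian motion. {\it Ann. Probab.} {\bf 23}, 767--775.

\bibitem{TX} Tudor, C. A. and Xiao, Y. (2007). Sample path properties of bifractional Brownian motion. {\it Bernoulli} {\bf 13}, 1023--1052.

\end{thebibliography}
\end{small}

\end{document}
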